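\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathsf m}
\newcommand{\md}{\mathsf d}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\He}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\n}{\nabla}
\newcommand{\ip}[2]{\langle\nabla #1,\nabla #2\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Ricci Bounds for Glued Non-Collapsed RCD Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We glue two non-collapsed $\RCD(K,n)$ spaces along an isometry of their intrinsic boundaries and prove that the result satisfies $\RCD(K,n)$ whenever it is complete. Completeness is necessary, and it is automatic for compact boundaries. This settles the gluing conjecture of Kapovitch, Ketterer and Sturm.

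For the proof we show that the boundary of a non-collapsed $\RCD$ space is locally quasiconvex and supports a Reilly inequality.
\end{abstract}

\section{Introduction}

A synthetic curvature bound should survive the constructions which produce singular spaces from smooth ones. For Alexandrov spaces, two basic constructions are cones and gluing along the boundary. Gluing preserves the lower curvature bound by a theorem of Petrunin \cite{Pe}, which extends Perelman's doubling theorem.

For Ricci bounds, cones over manifolds were treated by Bacher and Sturm \cite{BS}. They verify the curvature inequality away from the vertex and show that optimal transport does not see the vertex. Ketterer \cite{Ke1} extended their cone theorem to $\RCD$ spaces. Here we apply the cone theorem to the gluing problem, and one step of our proof resembles their result on the vertex.

\subsection{Statement of the Main Results}

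Let $(X,\md,\mathcal H^n)$ be a non-collapsed $\RCD(K,n)$ space, $n\ge2$. A point is called \emph{flat} if the half-space $(\R^n_+,0)$ is a tangent cone there. The \emph{boundary} $\partial X$ is the closure of the set of flat points \cite{DG,BNS}. It carries the induced length metric $\md_{\partial X}$, with values in $[0,\infty]$.

Given two such spaces and a bijection $\mathcal I:\partial X_0\to\partial X_1$, the \emph{glued space} $X_0\cup_{\mathcal I}X_1$ arises by identifying $x$ with $\mathcal I(x)$. Its distance is the largest pseudometric for which both inclusions are $1$-Lipschitz.

\begin{theorem}\label{main}
Let $X_0,X_1$ be non-collapsed $\RCD(K,n)$ spaces with non-empty boundaries, and let $\mathcal I$ be an isometry of $(\partial X_0,\md_{\partial X_0})$ onto $(\partial X_1,\md_{\partial X_1})$. Then $Y=X_0\cup_{\mathcal I}X_1$ is a locally compact length space. If $Y$ is complete, in particular if $\partial X_0$ is compact, then $(Y,\md_Y,\mathcal H^n)$ satisfies $\RCD(K,n)$.
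\end{theorem}

This was conjectured by Kapovitch, Ketterer and Sturm \cite{KKS}. Their formulation does not mention completeness, which is part of the $\RCD$ condition and can fail; see Example \ref{ideal}.

They proved the assertion under the additional hypothesis that $X_0,X_1$ are Alexandrov spaces. For smooth and weighted manifolds see \cite{PS,Ke2}. Ketterer also treated doubles of non-collapsed limits of manifolds with convex boundary; see the account in \cite{Eq}, where conditions on the double of a general space are studied. For the measure contraction property the corresponding statement is false \cite{Ri}.

The two sides of $Y$ are related only through the lengths of curves in their boundaries. It is not obvious that $\mathcal I$ is even continuous. This follows from our second result.

\begin{theorem}\label{qc}
The metrics $\md_{\partial X}$ and $\md$ are bi-Lipschitz equivalent on a $\md$-neighbourhood in $\partial X$ of each boundary point.
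\end{theorem}

The proof of Theorem \ref{main} has three parts.
\begin{itemize}
\item[(a)] The boundary is mean convex (Section 2). We compute near flat points. The remaining boundary points are removed by induction on $n$, using the cone theorem.
\item[(b)] Transport to the boundary does not see the non-flat points. Together with (a), this gives a Reilly inequality on each side whose boundary term is intrinsic (Sections 3 and 4).
\item[(c)] If the two sides are coupled by a Robin condition, the sum of their boundary terms has the right sign. In the limit of strong coupling we obtain Bochner's inequality on $Y$ (Section 5).
\end{itemize}
The smooth models for (b) and (c) are Reilly's formula \cite{Re} and the $H^2$-estimates for Robin problems on convex domains \cite[Chapter 3]{Gr}.

\subsection{Basic Definitions and Notation}

A \emph{space} is a non-collapsed $\RCD(K,n)$ space. We write
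$$\m=\mathcal H^n,\quad \Sigma=\partial X,\quad \Omega=X\setminus\Sigma,\quad \sigma=\mathcal H^{n-1}|_\Sigma,\quad d=\md(\cdot,\Sigma).$$
Integrals over $\Sigma$ refer to $\sigma$, and other unspecified integrals refer to $\m$. Put $V(x,r)=\m(B_r(x))/(\omega_nr^n)$ and $\Theta(x)=V(x,0+)$. Convergence of spaces means pointed Gromov--Hausdorff convergence with uniform lower bounds on $K$ and on the volume of the unit ball.

The Laplacian is that of $X$, so harmonicity on an open set meeting $\Sigma$ includes a Neumann condition. A \emph{test function} is a bounded Lipschitz function in $D(\Delta)$ with bounded Laplacian. We use freely the calculus on doubling spaces with a Poincar\'e inequality \cite{HKST}, the existence of test cut-off functions, and the stability and approximation of harmonic functions under convergence \cite{AH}.

\subsection{The Curvature-Dimension Condition and the Boundary}

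We collect the results that we quote.

\begin{lemma}\label{facts}
\begin{itemize}
\item[(i)] \cite{DG} Under convergence, $\m$ converges and $\Theta$ is lower semicontinuous. We have $\Theta\le\frac12$ on $\Sigma$, and the non-flat points with $\Theta<1$ form a set of dimension at most $n-2$. If $K=0$ and $V(o,\cdot)$ is constant, then $X$ is a cone with vertex $o$. The vertices of a cone form its maximal Euclidean factor.
\item[(ii)] \cite{BS,Ke1} For $n\ge3$, a cone is a non-collapsed $\RCD(0,n)$ space if and only if its link is a non-collapsed $\RCD(n-2,n-1)$ space.
\item[(iii)] \cite{Gi,Ha,Ji} The tangent module has rank $n$. If $\Delta f\in L^2$ locally, then $\He f\in L^2$ locally, $\tr\He f=\Delta f$ and $|\n|\n f||\le|\He f|$. If $\Delta f\in W^{1,2}\cap L^\infty$ locally, then $f$ is locally Lipschitz and, as measures,
\begin{equation}\label{boch}
\tfrac12\Delta|\n f|^2\ge|\He f|^2+\ip f{\Delta f}+K|\n f|^2.
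\end{equation}
\item[(iv)] \cite{De} Almost every pair of points is joined by a geodesic inside $\{\Theta=1\}\subset\Omega$.
\item[(v)] \cite{CM} For closed $A\ne\emptyset$, the measure $\m|_{X\setminus A}$ disintegrates along maximal geodesics which start on $A$ and realize the distance $d_A$ from it. We call them \emph{needles}. They carry $\mathsf{CD}(K,n)$ densities $h$, and $\Delta d_A$ is $(\log h)'\m$ minus a non-negative singular measure.
\item[(vi)] \cite{AGS,EKS,CMi} An infinitesimally Hilbertian metric measure space satisfies $\RCD(K,n)$ if its volume grows at most exponentially, Sobolev functions with $|\n f|\le1$ have $1$-Lipschitz representatives, and
\begin{equation}\label{BE}
\tfrac12\int|\n f|^2\Delta\vp\ge\int\vp\big(\tfrac1n(\Delta f)^2+\ip f{\Delta f}+K|\n f|^2\big)
\end{equation}
for all $f,\vp\in D(\Delta)$ with $\Delta f\in W^{1,2}$, $\vp\ge0$ and $\vp,\Delta\vp\in L^\infty$.
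\end{itemize}
\end{lemma}

A ball $B_r(y)$ is called \emph{$\delta$-flat} if $y\in\Sigma$, $|K|r^2\le\delta^3$ and $V(y,r/\delta)\ge\frac12-\delta$. By Bishop--Gromov, smaller balls about nearby points of $\Sigma$ are then $\delta'$-flat, where $\delta'\to0$ as $\delta\to0$.

\begin{lemma}[{\cite[Theorems 1.2, 1.4, 1.8 and Section 8]{BNS}}]\label{bns}
\begin{itemize}
\item[(i)] $\Sigma$ is $(n-1)$-rectifiable. If $|K|r^2\le1$ and $V(x,r)\ge v$, then with $C=C(n,v)$,
$$\sigma(B_r(x))\le Cr^{n-1},\qquad \m(B_r(x)\cap\{d<s\})\le Csr^{n-1}.$$
\item[(ii)] Under convergence of spaces, $\sigma$ converges weakly.
\item[(iii)] As $\delta\to0$, spaces rescaled at $\delta$-flat balls converge to $(\R^n_+,0)$, together with their boundaries. For $\delta\le\delta(n)$ we have $\sigma(B_r(y))\ge cr^{n-1}$, and there is a homeomorphism $\Phi$ of $\Sigma\cap B_r(y)$ onto an open subset of $\R^{n-1}$ containing $B_{r/2}(0)$, with $\Phi(y)=0$ and
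$$c\,\md(z,z')^2/r\le|\Phi(z)-\Phi(z')|\le C\md(z,z').$$
\end{itemize}
\end{lemma}

Two consequences will be used repeatedly. First, a function $v\in W^{1,2}_{loc}(\Omega)$ with $v,|\n v|\in L^2$ near a point of $\Sigma$ belongs to $W^{1,2}$ near that point. Indeed, Lemma \ref{facts}(iv) and the segment inequality give the Poincar\'e inequality for the pair $(v,|\n v|)$ on all small balls of $X$.

Second, put $\rho_t(s)=\frac2t(1-\frac st)_+$ and abbreviate $\rho_t(d)$ by $\rho_t$. Locally, $\sigma$ and $\rho_t\m$ give mass at most $Cr^{n-1}$ to $r$-balls. The boxing inequality \cite{KKST} therefore yields
\begin{equation}\label{trace}
\int_\Sigma|v|+\int\rho_t|v|\le C\int(|v|+|\n v|)
\end{equation}
for Sobolev functions supported in a fixed compact set, uniformly in $t\le1$. This defines traces. A scale-invariant version holds on small balls.

\section{Mean Convexity of the Boundary}

We argue by induction on $n$. From now on, if $n\ge3$, Theorem \ref{main} is assumed in dimension $n-1$. The following estimates were obtained in \cite{BNS} for limits of smooth manifolds.

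\begin{theorem}\label{lap}
If $\Sigma\neq\emptyset$, then $\Delta d\le-Kd$ on $\Omega$. Moreover, $\sigma(B_r(y))\ge c(n,v)r^{n-1}$ whenever $y\in\Sigma$, $|K|r^2\le1$ and $V(y,r)\ge v$.
\end{theorem}

\begin{definition}
A continuous function $f$ on an open set $O\subset X$ is \emph{Dirichlet harmonic} if it vanishes on $O\cap\Sigma$ and is harmonic on $O\cap\Omega$. It is \emph{good} if, in addition, $|\He f|\in L^2_{loc}(O)$ and $q=|\n f|^2$ satisfies
\begin{equation}\label{good}
-\int\ip q\vp\ge2K\int\vp q\qquad\text{for }0\le\vp\in\Lip_c(O).
\end{equation}
\end{definition}

Goodness is a local property, and it suffices to test with squares $\vp=\phi^2$ of Lipschitz functions. For good $f$ the measure $\Delta q-2Kq$ is non-negative, so \eqref{boch} holds across $\Sigma$. Furthermore,
\begin{equation}\label{lip}
\sup_{B_r(x)}|\n f|\le C(n)r^{-1}\sup_{B_{2r}(x)}|f|\qquad\text{if }B_{2r}(x)\subset O,\ |K|r^2\le1.
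\end{equation}
To see this, let $p_s$ be the heat kernel based in $B_r(x)$ and let $\zeta$ be a cut-off between $B_{4r/3}(x)$ and $B_{3r/2}(x)$. By \eqref{good} and the Gaussian bounds \cite{JLZ},
$$\frac{d}{ds}\int q\zeta p_s\ge2K\int q\zeta p_s-Cr^{-2}\fint_{B_{3r/2}(x)}q\qquad(s<r^2).$$
Integrate in $s$ and apply Caccioppoli's inequality to the subharmonic function $|f|$.

We call $\Sigma$ \emph{thick} in an open set if $\sigma(B_s(z))\ge cs^{n-1}$ for all $z\in\Sigma$ in this set and all $s\le s_0$, for some $c,s_0>0$. By \eqref{trace} this is a capacity density condition. Harmonic functions with zero Sobolev boundary values are then uniformly H\"older continuous up to $\Sigma$ \cite{BMS}. If converging spaces have uniformly thick boundaries, then the boundaries converge by Lemma \ref{bns}(ii), and bounded Dirichlet harmonic functions subconverge locally uniformly to a Dirichlet harmonic function.

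\begin{lemma}\label{core}
There is $\delta=\delta(n)>0$ with the following property. If $B_1(p)$ is $\delta$-flat and $w$ is Dirichlet harmonic on $B_{1/\delta}(p)$ with $|w-d|\le\delta$, then $w$ is good on $B_1(p)$.
\end{lemma}

\begin{proof}
Put $\ep=\frac1{100}$ and $q=|\n w|^2$. We first choose a small $\lambda=\lambda(n)$ and then $\delta$. Constants $c,C$ depend only on $n$, and $o(1)$ tends to zero with $\delta$. We only use balls $B_r(y)$ with $y\in\Sigma\cap B_3(p)$ and $r\le1$. Indices $i,j$ run from $1$ to $n-1$, and $k,l$ from $1$ to $n$. Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $[0,\frac13]$ and $\chi=1$ on $[\frac23,\infty)$.

\smallskip
\emph{Step 1: Coordinates.} Choose a harmonic map $u:B_{40}(p)\to\R^{n-1}$ that is $o(1)$-close to the tangential coordinates of $\R^n_+$. We claim that every ball has a \emph{normalization} $(T,a)\in GL(n-1)\times(0,\infty)$, meaning that
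$$U=\big(T(u-u(y)),\,w/a\big)$$
is $o(1)r$-close on $B_{30r}(y)$ to a pointed $o(1)r$-isometry onto the half-ball. This is a variant of the transformation theorem of \cite{CJN}.

It suffices to find $\vartheta=\vartheta(n)$ such that each small relative error $\omega$ is inherited from radius $r$ to radius $\vartheta r$, once $\delta\le\delta(\omega)$. Scale to $r=1$ and let $\delta\to0$. The limit of $U$ extends harmonically by reflection, evenly in its first $n-1$ components and oddly in the last. Its derivative $DU(0)$ is block diagonal, and $DU(0)^{-1}U$ is $C\omega\vartheta^2$-close to the identity on $B_{30\vartheta}$. This proves the claim.

Fix one normalization for each ball. Those of nearby balls of comparable radii agree up to rotations and a relative error $o(1)$. Thus $cr^\ep\le a\le Cr^{-\ep}$. After scaling a ball to $r=1$, we have on $B_{10}(y)$
\begin{equation}\label{crude}
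cd^{1+\ep}\le U^n\le Cd^{1-\ep},\qquad|\n U^n|\le Cd^{-\ep},\qquad|\n U^i|\le C.
\end{equation}

Let $G^{kl}=\ip{U^k}{U^l}$ and $E=E(G-I)$, where $E(h)=h-\frac12(\tr h)I$. The tensor $\sum_k\n U^k\otimes\n U^k$ has the same eigenvalues as $G$, and $\tr\He U^l=0$. Hence on $\Omega$,
\begin{equation}\label{gauge}
\operatorname{div}\sum_kE^{kl}\n U^k=\sum_k\He U^l(\n U^k,\n U^k)=O(|G-I|\,|\He U|).
\end{equation}

Define measures $\mu^{ij}=(\Delta-2K)\ip{u^i}{u^j}$ on $B_{40}(p)$ and $\nu=(\Delta-2K)q$ on $B_{40}(p)\cap\Omega$. By \eqref{boch}, $\mu\ge2\langle\He u^i,\He u^j\rangle$ as matrices and $\nu\ge2|\He w|^2$. Put
$$e(y,r)^2=r^{2-n}\Big[\tr(T\mu T^t)(B_r(y))+a^{-2}\int_{B_r(y)}(d/r)^{3/2}d\nu\Big]+\delta r^2.$$
The $\nu$-mass of a Whitney ball of radius $s$ is at most $Cs^{n-2}$ times the supremum of $q$ on the doubled ball. So, in the units of \eqref{crude}, the layer $d\approx s$ contributes at most $Cs^{1/2-2\ep}$ to the second term. Since $G\to I$ in $L^1_{loc}$, it follows that $e=o(1)$.

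\smallskip
\emph{Step 2: Decay.} We claim that, after a change of size $o(1)$, the normalization of $B_{\lambda r}(y)$ satisfies
\begin{equation}\label{decay}
\fint_{B_{9\lambda r}(y)\cap\{d>\lambda r/5\}}|G-I|^2\le C\lambda^2e(y,r)^2.
\end{equation}
It suffices to check this along a subsequence of any sequence of balls with $\delta\to0$, scaled to $r=1$. Let $\bar G$ be the mean of $G$ on a fixed interior ball. Adjust $(T,a)$ so that the two diagonal blocks of $\bar G$ are identities. Then
\begin{equation}\label{wp}
\int_{B_{1/10}(y)}d^{-2/5}|G-\bar G|^2\le C\int_{B_1(y)}d^{8/5}|\n G|^2\le Ce^2.
\end{equation}
For the first inequality, join a Whitney ball at height $2^{-m}$ to the fixed ball by a chain with boundedly many balls at each height $2^{-m'}$, $m'\le m$. Apply the Poincar\'e inequality along the chain and Cauchy--Schwarz with weights $2^{(m-m')/2}$. The layer $d\approx2^{-m}$ fills a fraction $C2^{m'-m}$ of a ball of radius $2^{-m'}$. The sum over $m$ therefore converges, as $\frac25+\frac12<1$. The second inequality follows from \eqref{crude}.

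Put $\tau=e+|\bar G-I|$, so that $\tau\to0$. A subsequence of $(G-I)/\tau$ converges to some $h$, weakly in $L^2(B_{1/10})$ and strongly away from the boundary. Locally in the interior $\Delta G$ has mass $O(\tau^2)$, so $h$ is harmonic there. For the block $G^{ij}$ this mass bound and a $W^{1,2}$-bound hold up to $\Sigma$. Hence the even extension of $h^{ij}$ is harmonic.

Let $\Psi\in C_c^\infty(B_{1/20}(0))$ and $s=\tau^{5/4}$. Test \eqref{gauge} for $l=i$ with $\Psi(U)\chi(U^n/s)$. By \eqref{crude} and \eqref{wp}, the quadratic errors are at most a constant times
$$\tau^2+\int_{\{U^n>s/3\}}|G-I||\He U|+\frac1s\int_{\{U^n<s\}}|G-I|^2\le C\tau^2s^{-2/3}=C\tau^{7/6}.$$
The only linear term containing $\chi'$ can be rewritten, since $U^i$ is harmonic across $\Sigma$:
$$\frac1s\int G^{in}\Psi(U)\chi'=\int(1-\chi)\ip{U^i}{\Psi(U)}=O(s^{9/10})=O(\tau^{9/8}).$$
Dividing by $\tau$ gives $\int_{\R^n_+}\sum_kE(h)^{ki}\partial_k\Psi=0$. For $l=n$ the same identity holds if $\Psi$ is supported in $\{x_n>0\}$, and by a cut-off argument if $\Psi$ vanishes on $\{x_n=0\}$.

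Extend $h^{in}$ oddly and the other entries evenly. Then $\operatorname{div}E(h)=0$ on the full ball $B_{1/20}$. After mollification in the tangential variables, these equations give first $h^{in}\in W^{1,2}$ and then $h^{nn}-\sum_ih^{ii}\in W^{2,2}$. So $h^{nn}$ is harmonic across $\{x_n=0\}$. Then $\partial_nh^{in}$ is smooth, and $h^{in}$ is harmonic as well.

Thus $h$ is harmonic, $h(0)$ is block diagonal, and $|h(x)-h(0)|\le C|x|$ near $0$. The mixed entries of $h$ vanish at $0$, so \eqref{wp} on a small fixed ball gives $|\bar G-I|\le Ce+\tau/2$ eventually. That is, $\tau\le Ce$. Renormalizing by $(I+\tau h(0))^{-1/2}$ proves \eqref{decay}.

\smallskip
\emph{Step 3: The flux of $q$.} Fix $0\le\phi\in\Lip_c(B_1(p))$ and let $\vp=\phi^2$. Constants $C'$ may depend on $\phi$ and $\lambda$. Define
$$A(r)=\int_{\{d<r\}}\vp a^2\,d\tr(T\mu T^t),\qquad M(r)=A(r)+\int_{\{d<r\}}\vp\,(d/r)^{3/2}d\nu,$$
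where at each point $(T,a)$ belongs to the $r$-ball about a nearby boundary point.

For $t\le\lambda/10$ choose a maximal $t$-separated set of points $y\in\Sigma\cap B_2(p)$. Choose $C/t$-Lipschitz functions $\xi_y\ge0$, supported in $B_{3t}(y)$, whose sum is $1$ on $B_{3/2}(p)\cap\{d\le t\}$. Normalize $B_t(y)$ as in \eqref{decay}, with $r=t/\lambda$. Put
$$b_y=\lambda\sum_{\md(y,y')<6t}e(y',t/\lambda),\qquad \hat b_y=b_y+e(y,3t).$$
By \eqref{decay}, neighbouring normalizations agree up to rotations and a relative error $Cb_y$.

Let $\eta_y=\chi(w/(a_yt))$ and $\eta=\sum\xi_y\eta_y$, with $\eta=1$ for $d\ge t$. These functions pass from $0$ to $1$ in the layer $t/4<d<3t/4$. There $|\n\eta-\sum\xi_y\n\eta_y|\le Cb_y/t$ on $B_{3t}(y)$. In the normalization at $y$, set
$$g_y=a_y^2\sum_iG^{ii},\qquad Z_y=\frac{a_y^2}t\chi'(U^n/t)\sum_iG^{in}\n U^i.$$
Equation \eqref{gauge} for $l=n$ gives
$$\ip{\eta_y}q=\ip{\eta_y}{g_y}-2\operatorname{div}Z_y+O\Big(a_y^2\frac{|G-I|}t\Big(|\He U|+\frac{|G-I|}t\Big)\Big).$$
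The error is supported in the layer, and its integral over $B_{3t}(y)$ is at most $Ca_y^2t^{n-2}b_y\hat b_y$. Against $\vp\xi_y$, the two main terms integrate to
$$\int\vp\xi_y(1-\eta_y)\,d\Delta g_y+\int\langle R_y,\n(\vp\xi_y)\rangle,\qquad R_y=(1-\eta_y)\n g_y+2Z_y.$$
The $L^1$-norm of $R_y$ on $B_{3t}(y)$ is at most $Ca_y^2t^{n-1}\hat b_y$. For neighbours, $R_y-R_{y'}$ satisfies this bound on the overlap with an extra factor $b_y$. Since $\sum\n\xi_y=0$, only such differences enter $\sum\langle R_y,\n\xi_y\rangle$. Finally, $(\Delta-2K)g_y=a_y^2\tr(T_y\mu T_y^t)\ge0$. Therefore $J(t)=\int\vp\ip\eta q$ satisfies
$$J(t)\ge cA(t/4)-\sum_ya_y^2t^{n-2}\big(C\phi(y)^2b_y\hat b_y+C't\phi(y)\hat b_y+C't^2\big).$$

We have $\sum a_y^2t^n\le Ct^{1-2\ep}$. For $r\in\{3t,t/\lambda\}$ the balls $B_r(y)$ overlap at most $C(r/t)^{n-1}$ times, and $\phi(y)^2\le2\vp+C't^2$ on $B_{2r}(y)$. Hence
$$\sum_ya_y^2t^{n-2}\phi(y)^2e(y,r)^2\le C\frac rtM(r)+C't^{1-2\ep}.$$
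Using $b_y\hat b_y\le\lambda^{-1/2}b_y^2+\lambda^{1/2}\hat b_y^2$, and Young's inequality for the middle term, we obtain
\begin{equation}\label{flux}
J(t)\ge cA(t/4)-C\lambda^{1/2}\big(M(3t)+M(t/\lambda)\big)-C't^{1-2\ep}.
\end{equation}

\emph{Step 4: Absorption.} By the definition of $\nu$,
\begin{equation}\label{ident}
\int\vp\eta\,d\nu+J(t)=-\int\eta\ip q\vp-2K\int\vp\eta q.
\end{equation}
The right side is at most $\frac12\int\vp\eta\,d\nu+C'$. Thus $Q(t)=A(t/4)+\int_{\{d\ge t\}}\vp\,d\nu$ satisfies
$$Q(t)\le C'+C\lambda^{1/2}\big(M(3t)+M(t/\lambda)\big)\qquad(t\le\lambda/10).$$
Moreover, $M(r)\le Q(4r)+C\sum_{m\ge1}2^{-3m/2}Q(2^{-m}r)$, and Step 1 gives $Q(t)\le C't^{-1-2\ep}$.

For $\kappa>0$ the number $S=\sup_{t\le4}Q(t)/(1+\kappa t^{-5/4})$ is therefore finite, and $S\le C'+C\lambda^{1/2}S$. Choose $\lambda$ small and let $\kappa\to0$. Then $Q$ is bounded. Hence $\phi|\He w|\in L^2$, and $M(t)-A(t)\to0$ as $t\to0$. For small $\lambda$, \eqref{flux} now gives
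$$\limsup_{t\to0}J(t)\ge(c-2C\lambda^{1/2})\limsup_{t\to0}A(t)\ge0.$$
So \eqref{ident} implies \eqref{good}.
\end{proof}

\begin{lemma}\label{flat}
There is $\delta_1(n)>0$ such that every Dirichlet harmonic function on an open subset of a $\delta_1$-flat ball is good.
\end{lemma}

\begin{proof}
Let $y\in\Sigma$ lie in the domain of $f$, and scale a small ball about $y$ to radius $1$. Let $w$ be harmonic on $B_{2/\delta}(y)\cap\Omega$ with boundary values $d$. As $\delta_1\to0$ it converges to $x_n$, so we may assume $|w-d|\le\delta/2$ on $B_{1/\delta}(y)$. Lemma \ref{core} applies to $w$, and to $w+f$ if $|f|\le\delta/2$ on that ball. By \eqref{lip} and homogeneity, for small $r$,
$$\sup_{B_{r/2}(y)}|\n f|\le Cr^{-1}\sup_{B_{r/\delta}(y)}|f|.$$
In particular $\alpha=\limsup_{r\to0}r^{-1}\sup_{B_r(y)}|f|$ is finite. If $\alpha=0$, then $q=|\n f|^2$ tends to zero at $y$.

If $\alpha>0$, blow up $f/\alpha$ along radii realizing the upper limit. The limit is bounded by the distance from the vertex, and its modulus has supremum $1$ on the unit ball. On $\R^n_+$ the only such Dirichlet harmonic functions are $\pm x_n$. By compactness, for small $\delta_1$ a rescaling of $\pm f/\alpha$ satisfies the hypothesis of Lemma \ref{core}. So $f$ is good near $y$.

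Thus $f$ is good outside a relatively closed set at whose points $q$ tends to zero. For $\tau>0$, the function $(q-\tau)_+$ vanishes near this set, so $\Delta(q-\tau)_+\ge2Kq1_{\{q>\tau\}}$ everywhere. Caccioppoli's inequality allows us to let $\tau\to0$, which gives \eqref{good}. The Radon measure $\Delta q-2Kq$ dominates $|\He f|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lap}]
Let $O$ be the open set of points near which $\Sigma$ is thick and all locally defined Dirichlet harmonic functions are good. It contains $\Omega$ and all $\delta_1$-flat balls. We show in Steps 1--4 that $O=X$.

\smallskip
\emph{Step 1: Cones.} Let $\mathcal C$ be a non-collapsed $\RCD(0,n)$ cone with vertex $o$ and non-empty boundary. Then $\partial\mathcal C$ is the cone over the boundary of the link. By the cosine formula, the double of $\mathcal C$ is the cone over the double of the link. It satisfies $\RCD(0,n)$ by the induction hypothesis and Lemma \ref{facts}(ii). For $n=2$ it is a flat cone of angle at most $2\pi$, and the same conclusion holds.

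Odd extensions of Dirichlet harmonic functions on $\mathcal C$ are harmonic on the double, hence locally Lipschitz. Also, $\partial\mathcal C$ cuts each ball about $o$ in the double into halves. The relative isoperimetric inequality gives $\sigma(B_r(o))\ge c(n)\Theta(o)r^{n-1}$.

\smallskip
\emph{Step 2: The lower bound on $\sigma$ holds if $B_r(y)\subset O$.} Otherwise take a convergent sequence with $r=1$ and $\sigma(B_1(y_k))\to0$. Let $A$ be the limit of $\Sigma_k\cap\bar B_{3/4}(y_k)$. Since $\Theta\le\frac12$ on $A$, Lemmas \ref{facts}(i) and \ref{bns}(ii) give $\mathcal H^{n-1}(A)=0$.

Choose closed balls $W_k\subset B_{1/4}(y_k)$ converging to a ball disjoint from $A$. Let $f_k$ be the capacitary potential of $W_k$ in $B_1(y_k)\cap\Omega_k$. By \eqref{lip}, the $f_k$ are uniformly Lipschitz near $A\cap B_{1/2}$. Their limit $f\ge0$ is non-constant, vanishes on $A\cap B_{1/2}$ and is superharmonic on $B_{1/2}\setminus A$. An $\mathcal H^{n-1}$-null set is removable for a superharmonic function which is Lipschitz near it. This contradicts the strong minimum principle.

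\smallskip
\emph{Step 3: Thickness.} Suppose $Z=X\setminus O$ is non-empty, and put $\Theta_*=\sup_Z\Theta$. For $\eta>0$ choose $p\in Z$ with $\Theta(p)>\Theta_*-\eta$. By Bishop--Gromov there is $r_0$ with $|K|r_0^2\le\eta^3$ such that, for $x\in B_{r_0/\eta}(p)$ and $r\le r_0/\eta$,
$$V(x,r)\ge\Theta_*-2\eta,\qquad\text{and}\qquad V(x,r)\le\Theta_*+2\eta\ \text{ if }x\in Z.$$
Consider rescalings of balls $B_r(y)$ with $y\in Z\cap B_{r_0}(p)$ and $r\le r_0$, as $\eta\to0$. Every limit is a cone, and every limit of points of $Z$ is a vertex.

Step 1 and Lemma \ref{bns}(ii) yield $c_2=c_2(n,\Theta_*)>0$ with the following property. Given $c>0$, for small $\eta$ the inequality $\sigma(B_r(y))\ge cr^{n-1}$ implies
$$\sigma(B_s(y'))\ge c_2s^{n-1}\qquad\text{for }y'\in Z\cap B_r(y),\ r/2\le s\le2r.$$
Take a flat point within $r_0/10$ of $p$ and a point $y_1\in Z$ nearest to it. Step 2 gives the hypothesis for one ball about $y_1$, with some $c=c(n,\Theta_*)\le c_2$. Propagate it up to radius $r_0$, across to any $y\in Z\cap B_{r_0/2}(p)$, and down to all smaller radii. For any other boundary ball near $p$, the ball of half the radius either meets $Z$ or is covered by Step 2. So $\Sigma$ is thick in $B_{r_0/4}(p)$ at radii below $r_0/4$, with a constant independent of $\eta$.

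\smallskip
\emph{Step 4: Removal of $Z$.} Let $y\in Z\cap B_{r_0/8}(p)$, let $r\le r_0/100$, and let $f$ be bounded and Dirichlet harmonic on $B_{4r}(y)$. We claim that, for small $\eta$, the set $Z\cap\bar B_r(y)$ is covered by finitely many balls $B_{r_j}(y_j)$ centred on it, with $r_j\le r/10$ and
$$\sum_jr_j^{n-4}\sup_{B_{4r_j}(y_j)}f^2\le\tfrac12r^{n-4}\sup_{B_{4r}(y)}f^2.$$
Otherwise normalize $r=1$ and $\sup|f|=1$, and pass to a limit as $\eta\to0$. By thickness the limit cone has boundary and the limit function is Dirichlet harmonic. The cone is not a half-space, since $y\notin O$. So its vertices form a factor $\R^k$ with $k\le n-2$.

Cover the unit ball of this factor by $C\lambda^{-k}$ balls of radius comparable to $\lambda$. If $k\le n-3$, the Lipschitz bound of Step 1 makes the sum $O(\lambda)$. If $k=n-2$, the cone is a Euclidean wedge of angle less than $\pi$. The limit function then vanishes to some order $1+\beta>1$ on the edge, and the sum is $O(\lambda^{2\beta})$. For small $\lambda$ these coverings transfer to the sequence, a contradiction.

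Iterating the claim makes the sum arbitrarily small. By Caccioppoli's inequality we obtain cut-offs $\zeta$ which vanish near $Z\cap\bar B_r(y)$ and satisfy $\zeta\to1$ a.e.\ and $\int q|\n\zeta|^2\to0$. Test \eqref{boch} with $\zeta^2\phi^2$, where $\phi\in\Lip_c(B_r(y))$. This first bounds $\|\zeta\phi\He f\|_2$ and then gives \eqref{good} in the limit. Hence $p\in O$, a contradiction. So $O=X$, and Step 2 proves the bound on $\sigma$.

\smallskip
\emph{Step 5: Laplacian comparison.} Let $f\in W^{1,2}_0(\Omega)$ have Laplacian $F\in L^2$ on $\Omega$. For compactly supported test functions $\vp\ge0$ we claim
$$\int\tfrac12|\n f|^2\Delta\vp+F\ip f\vp+\vp F^2-K\vp|\n f|^2\ge0.$$
On a ball $B\supset\operatorname{supp}\vp$, approximate $F$ in $L^2$ by $F_k\in\Lip_c(B\cap\Omega)$, and solve $\Delta f_k=F_k$ with $f_k-f\in W_0^{1,2}(B\cap\Omega)$. Near $\Sigma\cap B$ the $f_k$ are Dirichlet harmonic, hence good. So they satisfy \eqref{boch} on $B$, and the claim follows in the limit.

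Now put $h=\min\{d,(R-\md(o,\cdot))_+\}$ for a fixed point $o$, and solve $f-\tau\Delta f=h$ in $W^{1,2}_0(\Omega)$. The claim gives $(1+2K\tau-\tau\Delta)|\n f|^2\le1$ distributionally on $X$. Testing with the resolvent of $X$ yields $|\n f|^2\le(1+2K\tau)^{-1}$. Therefore $f\le(1+2K\tau)^{-1/2}d$, and $\Delta f\le(-K+O(\tau))d$ wherever $h=d$. Let $\tau\to0$ and then $R\to\infty$.
\end{proof}

From now on $\sigma$ is known to be locally Ahlfors regular, and boundaries converge whenever spaces do.

\section{The Intrinsic Geometry of the Boundary}

The first lemma adapts the maximum principle argument of Kasue \cite{Ka}.

\begin{lemma}\label{conn}
If $K=0$ and $V\ge v>0$ for all balls, then $\Sigma$ is connected.
\end{lemma}

\begin{proof}
Suppose $\Sigma=A\sqcup B$ with $A,B$ closed and non-empty, and put $e=d_A+d_B>0$. Ekeland's principle gives points $x_k$ with $e\ge e(x_k)-\md(x_k,\cdot)/k$. Rescale so that $e(x_k)=1$ and pass to a limit. We may thus assume that $e$ attains its minimum $1$. It then does so at a point of $\Omega$.

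Near $A$ we have $d_A=d$. By Theorem \ref{lap}, the densities $h$ on the needles of $d_A$ are initially non-increasing. They remain so because $h^{1/(n-1)}$ is concave. Hence $d_A$, and likewise $d_B$, is superharmonic on $\Omega$. This set is connected by Lemma \ref{facts}(iv), so $e\equiv1$. Lemma \ref{bns}(i) now gives $\m(B_R)\le CR^{n-1}$, a contradiction.
\end{proof}

Following Semmes \cite{Se}, we find curves in $\Sigma$ as fibres of maps. Let $\Phi$ be as in Lemma \ref{bns}(iii), and fix a direction $\xi\in\R^{n-1}$. The preimages $\Gamma_z$, $z\in\xi^\perp$, of the chords of $B_{r/2}(0)$ parallel to $\xi$ are arcs. The coarea formula \cite{AK} gives
\begin{equation}\label{coarea}
\int_{\xi^\perp}\int_{\Gamma_z}g\,d\mathcal H^1dz=\int_{\Phi^{-1}(B_{r/2}(0))}gJ_\xi\,d\sigma.
\end{equation}
Here $J_\xi\le C$, and $J_\xi>0$ wherever the tangential differential $D\Phi$ is invertible. For $n=2$ there is a single arc.

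\begin{proof}[Proof of Theorem \ref{qc}]
Let $(Q_v)$ be the assertion that there is $L$ with the following property in all spaces. If $y,z\in\Sigma$, $\md(y,z)\le r$, $|K|L^3r^2\le1$, and $V(x,s)\ge v$ whenever $\md(x,y)+s\le Lr$, then $\md_{\partial X}(y,z)\le Lr$. We have to prove $(Q_v)$ for every $v>0$.

It suffices to join $y$ to $z$ by curves in $\Sigma$ of total length at most $Lr/10$, with at most three gaps of size at most $r/10$. Indeed, for $L\ge2$ the gaps inherit the hypotheses. Iteration then produces a curve of length at most $\frac{Lr}{10}\sum_j(3/10)^j$.

For $v$ close to $\frac12$ and large $L$, use $\Phi$ on a large fixed multiple of $B_r(y)$. The preimages of the $cr$-balls about $\Phi(y)$ and $\Phi(z)$ lie within $r/10$ of $y$ and $z$. By \eqref{coarea}, some arc between them has length at most $Cr$. Thus $v_*=\inf\{v>0:(Q_v)\text{ holds}\}$ is less than $\frac12$.

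Suppose $v_*>0$. Then the statement with gaps fails for $v=v_*-1/k$ and $L=k$. Scale counterexamples to $r=1$ and pass to a limit, in which $K=0$ and $V\ge v_*$. Call a boundary point of the limit \emph{tame} if $\Theta>v_*$ there. By $(Q_v)$ for some $v>v_*$, points of $\Sigma_k$ near a tame point have uniformly bounded intrinsic distances.

If all boundary points are tame, Lemma \ref{conn} provides a finite chain of such neighbourhoods from $y$ to $z$. Otherwise some $o\in\Sigma$ has density $v_*$, so the limit is a cone with vertex $o$. Choose flat points close to $y$ and $z$, and follow the radial segments from them until close to $o$. These segments consist of flat, hence tame, points. In both cases we join $y_k$ to $z_k$ with bounded length and at most three small gaps. This is a contradiction.
\end{proof}

For Lipschitz $g$ on $\Sigma$, let $Dg$ be its tangential differential \cite{AK}. Blow-ups of $\Sigma$ at flat points are $\R^{n-1}$, so the tangent norms are Euclidean. Since $\sigma$ is locally doubling, $|Dg|$ is a.e.\ the local slope.

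\begin{lemma}\label{H1}
The operator $D$ is closable in $L^2(\sigma)$. Denote by $H^1(\Sigma)$ the closure of $\Lip_c(\Sigma)$ in its graph norm. An intrinsic isometry $\mathcal I$ between two boundaries is a locally bi-Lipschitz homeomorphism which preserves $\sigma$, $|Dg|$ and $H^1$.
\end{lemma}

\begin{proof}
By the area formula, $D\Phi$ is invertible on a definite fraction of each $\delta$-flat ball, inside $\Phi^{-1}(B_{r/2}(0))$. By the density theorem, countably many such sets cover $\sigma$-almost all of $\Sigma$. On each of them, the tangent directions $D\Phi^{-1}\xi$ of the arcs $\Gamma_z$ are dense as $\xi$ runs through a countable dense set. By \eqref{coarea}, null sets meet almost every arc in length zero, so the chain rule holds along almost every arc.

If $g_k\to0$ and $Dg_k\to\omega$ in $L^2$, a subsequence converges in the same way on almost every arc. So $\omega$ vanishes in all these directions, that is, $\omega=0$.

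By Theorem \ref{qc}, $\mathcal I$ and $\mathcal I^{-1}$ are locally Lipschitz. Since $\mathcal I$ preserves the speed along the arcs, its differential is a.e.\ an isometry. The area formula and the chain rule finish the proof.
\end{proof}

We also need that $\rho_t\m\rightharpoonup\sigma$ as $t\to0$. By Lemma \ref{bns}(i) and Theorem \ref{lap}, every weak limit is locally at most $C\sigma$. Near a flat point, both $\sigma$ and $\rho_t\m$ give mass approximately $\omega_{n-1}(Lt)^{n-1}$ to balls $B_{Lt}(x)$ with $d(x)\le t$ and $L$ large. By Fubini's theorem the limit has density $1$ at flat points, hence $\sigma$-a.e.

Apply \eqref{trace} after cutting off to a thin neighbourhood of $\Sigma$. It follows that
\begin{equation}\label{trconv}
\int\rho_tv_t\to\int_\Sigma v
\end{equation}
whenever Sobolev functions $v_t,v$ have supports in a fixed compact set, $v_t\to v$ in $L^1$, and the $|\n v_t|$ are equi-integrable.

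\begin{lemma}\label{tr}
Let $f\in W^{1,2}(X)$ satisfy $\Delta f=F\in L^2$ and $|\He f|\in L^2$ on $\Omega$. Then its trace lies in $H^1_{loc}(\Sigma)$, and there is $\partial_\nu f\in L^2_{loc}(\Sigma)$ with
$$\int\ip f\zeta+F\zeta=\int_\Sigma\zeta\,\partial_\nu f\qquad(\zeta\in\Lip_c(X)).$$
The trace of $|\n f|\in W^{1,2}(X)$ satisfies $|\n f|^2=|Df|^2+(\partial_\nu f)^2$.
\end{lemma}

\begin{proof}
Put $v=|\n f|$ and $v^*(y)=\sup_{r\le1}\fint_{B_r(y)}v$. Locally, the $L^2(\sigma)$-norm of $y\mapsto r\fint_{B_r(y)}|\n v|$ is at most $Cr^{1/2}\|\n v\|_2$. Telescoping over dyadic radii gives $v^*\in L^2_{loc}(\sigma)$. In the same way, locally and $\sigma$-a.e.,
\begin{equation}\label{haj}
\Big|f(y)-\fint_{B_r(y)}f\Big|\le Crv^*(y),\qquad|f(y)-f(z)|\le C\md(y,z)(v^*(y)+v^*(z)).
\end{equation}
Lipschitz truncation shows that $f\in H^1_{loc}(\Sigma)$. On $S_L=\{v^*\le L\}$, the function $|Df|$ is a.e.\ the slope of $f|_{S_L}$.

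Test $\Delta f=F$ with $\zeta\int_0^d\rho_t(s)\,ds$. By \eqref{trconv}, the left side of Green's formula is at most $\int_\Sigma|\zeta|v$ in modulus. This gives $\partial_\nu f$.

Almost every $y\in\Sigma$ is flat, a Lebesgue point of $\partial_\nu f$, a density point of some $S_L$, and an $L^2$-Lebesgue point of $v$ in $X$. It also satisfies $r^2\fint_{B_r(y)}F^2\to0$. At such a point, every blow-up of $f$ is harmonic in the open half-space, with gradient of constant length $v(y)$. So it is linear. By Lemma \ref{bns}(ii) its outer normal derivative is $\partial_\nu f(y)$. By \eqref{haj} its boundary values are the blow-up of $f|_{S_L}$. Hence the slope of $f|_{S_L}$ at $y$ is $(v(y)^2-\partial_\nu f(y)^2)^{1/2}$.
\end{proof}

\section{A Reilly Inequality}

We now use the needles of $d$ and write $u'=\ip ud$. By Theorem \ref{lap}, their densities satisfy
\begin{equation}\label{mono}
h(s_2)\le e^{|K|t^2}h(s_1)\qquad(0<s_1\le s_2\le t).
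\end{equation}
The first assertion below is our counterpart of the vertex theorem in \cite{BS}.

\begin{lemma}\label{needle}
Almost every needle starts at a flat point. If $u$ is a test function, then along almost every needle
$$u'(s)=\int_0^s\He u(\n d,\n d).$$
In particular $\|\rho_tu'\|_2\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
By \eqref{mono}, the needles starting in $B_r(y)$ carry mass at most $C_Rr^{-1}\m(B_{2r}(y))\le C_R'r^{n-1}$ in $\{d<R\}$. So those starting in a $\sigma$-null set carry no mass.

Translation along needles by a fixed length is an optimal transport, with potentials that are multiples of $d$. Restrict it to sets of needle segments on which the densities stay bounded. The second order differentiation formula of Gigli and Tamanini \cite{GT} then says that $u'$ is locally absolutely continuous along almost every needle, with derivative $\He u(\n d,\n d)$. By \eqref{mono} this derivative is integrable down to $s=0$.

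At a flat starting point, the needle blows up to the normal ray. The function $u$ blows up to a Lipschitz Neumann harmonic function on $\R^n_+$, which is independent of $x_n$. So $u'(0+)=0$. Finally, \eqref{mono} gives $\int\rho_t^2(u')^2\le C\int_{\{d<t\}}|\He u|^2$.
\end{proof}

For $f$ as in Lemma \ref{tr} and bounded Lipschitz $\vp$, put
$$\mathcal B_X(f,\vp)=\int\vp\big(F^2-|\He f|^2-K|\n f|^2\big)+F\ip f\vp-\He f(\n f,\n\vp).$$

\begin{theorem}[Reilly inequality]\label{reilly}
Let $H\in L^2(X)$, and let $\psi\in H^1(\Sigma)$ have compact support. Let $f\in W^{1,2}(X)$ be the weak solution of $f-\Delta f=H$ on $\Omega$ with $\partial_\nu f=\psi$. Then $|\He f|\in L^2$, and for every bounded Lipschitz $\vp\ge0$,
\begin{equation}\label{R}
\mathcal B_X(f,\vp)\ge-\int_\Sigma\big(2\vp\langle Df,D\psi\rangle+\psi\langle Df,D\vp\rangle\big).
\end{equation}
For $\psi$ supported in a fixed compact set, $\|\He f\|_2$ and the local $H^1(\Sigma)$-norms of $f$ are at most $C(\|H\|_2+\|\psi\|_{H^1})$.
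\end{theorem}

\begin{proof}
Assume first that $H\in\Lip_c(X)$, that $\psi$ is a compactly supported test function on $X$, and that $\vp$ is such a function or $\vp=1$. We spread the boundary datum over a layer. Write $\rho=\rho_t$, and let the test function $f_t$ solve
$$\Delta f_t=F_t-\psi\rho\quad\text{on }X,\qquad F_t=f_t-H.$$
By \eqref{trconv} and Rellich compactness, $\psi\rho_t\m\to\psi\sigma$ in the dual of $W^{1,2}$. So $f_t\to f$ in $W^{1,2}$.

Integrating \eqref{boch} gives $\mathcal B_X(f_t,\vp)\ge0$, with $\Delta f_t$ in the role of $F$. Its singular term is
\begin{align*}
\int\vp(\Delta f_t)^2&=\int\vp F_t^2-\vp\psi^2\rho^2-2\vp\psi\rho\Delta f_t\\
&=\int\vp F_t^2-\vp\psi^2\rho^2+2\rho\ip{f_t}{(\vp\psi)}-2|\rho'|\vp\psi f_t'.
\end{align*}
On each needle, extend $h$ by zero and define $\theta$ on $\{\rho h>0\}$ by $(\theta\rho h)(s)=\int_s^\infty|\rho'|h$. Mean convexity enters here: \eqref{mono} gives $0\le\theta\le e^{|K|t^2}$. By Lemma \ref{needle} and Fubini's theorem,
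$$\int|\rho'|\vp\psi f_t'=\int\theta\rho\big(\vp\psi\He f_t(\n d,\n d)+(\vp\psi)'f_t'\big).$$
The last summand contributes $o(1)$ as $t\to0$, by the same lemma.

Put $S_t=\He f_t+\theta\rho\psi\,\n d\otimes\n d$. Then
$$|\He f_t|^2+2\theta\rho\psi\He f_t(\n d,\n d)+\rho^2\psi^2=|S_t|^2+(1-\theta^2)\rho^2\psi^2.$$
The negative part of the last term has integral $O(t)$. Since also $\|\rho\vp'\|_2\to0$, we arrive at
\begin{multline}\label{Rt}
\int\vp\big(F_t^2-|S_t|^2-K|\n f_t|^2\big)+F_t\ip{f_t}\vp-S_t(\n f_t,\n\vp)\\
\ge-\int\rho v_t-o(1),\qquad v_t=2\vp\ip{f_t}\psi+\psi\ip{f_t}\vp.
\end{multline}
The function $v_t$ vanishes outside $\operatorname{supp}\psi$, and
$$|\n v_t|\le C\big(|S_t|+\rho|\psi'|+\rho|\vp'|+(1+|\He\psi|+|\He\vp|)|\n f_t|\big).$$
For $\vp=1$, \eqref{Rt} and \eqref{trace} give $\|S_t\|_2^2\le C(1+\|S_t\|_2)$. As $S_t=\He f_t$ on $\{d>t\}$, it follows that $\He f\in L^2$ and $S_t\rightharpoonup\He f$.

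Consequently the $|\n v_t|$ are equi-integrable for every $\vp$ under consideration. Test functions have zero normal derivative. So \eqref{trconv} and polarization in Lemma \ref{tr} show that $-\int\rho v_t$ converges to the right side of \eqref{R}. Lower semicontinuity proves \eqref{R}.

Every compactly supported Lipschitz function is a uniform limit of uniformly Lipschitz test functions with support in a fixed compact set: apply the heat flow and a cut-off. The approximants converge in $W^{1,2}(X)$ and, by Lemma \ref{H1}, weakly in $H^1(\Sigma)$. Together with a cut-off at infinity, this extends \eqref{R} to all $\vp$. It also shows that the $\psi$ considered so far are dense.

Finally, \eqref{R} with $\vp=1$, Lemma \ref{tr} and \eqref{trace} give the asserted bounds. By linearity, these extend the theorem to all $H$ and $\psi$.
\end{proof}

\section{Glued Spaces}

Let $Y$ be as in Theorem \ref{main}. By Lemma \ref{H1} we may identify the two boundaries, with their measures and $H^1$-spaces, and call them $\Sigma$.

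By Theorem \ref{qc}, a short excursion into one side can be replaced by a curve in $\Sigma$ of comparable length. So the inclusions $X_i\to Y$ are locally bi-Lipschitz embeddings, and local isometries off $\Sigma$. Thus $Y$ is a locally compact length space, $\mathcal H^n_Y=\m_0+\m_1$, and $Y$ is complete if $\Sigma$ is compact. From now on $Y$ is complete, hence proper.

Let $\mathcal W$ consist of the pairs in $W^{1,2}(X_0)\times W^{1,2}(X_1)$ with equal traces. On a small ball centred on $\Sigma$, the mean of $f\in\mathcal W$ over either side differs from the $\sigma$-mean of its trace by at most $Cr\fint|\n f|$, the average being taken over a larger ball. This follows from \eqref{trace} and Ahlfors regularity. So $\mathcal W$ satisfies local $(1,1)$- and $(2,2)$-Poincar\'e inequalities.

Discrete convolution now shows that $\Lip_c(Y)$ is dense in $\mathcal W$. Hence $\mathcal W=W^{1,2}(Y)$, and the Cheeger energy is the sum of those of the two sides. If $|\n f|\le1$, both components are $1$-Lipschitz and agree on $\Sigma$, so $f$ is $1$-Lipschitz on $Y$.

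\begin{lemma}\label{sum}
Let $f\in D(\Delta_Y)$. Then $|\He f|\in L^2$, $|\n f|\in\mathcal W$, and
\begin{equation}\label{BY}
\mathcal B_{X_0}(f,\vp)+\mathcal B_{X_1}(f,\vp)\ge0\qquad\text{for }0\le\vp\in\Lip_c(Y).
\end{equation}
\end{lemma}

\begin{proof}
Put $F=\Delta_Yf$ and $H=f-F$. Let $\vp=\phi^2$ with $\phi\in\Lip_c(Y)$. For solutions of $f-\Delta f=H$ off $\Sigma$, a lower bound for the left side of \eqref{BY} controls $\|\phi\He f\|_2$ in terms of $\|f\|_{W^{1,2}}$ and $\|H\|_2$. Such lower bounds therefore pass to strong $W^{1,2}$-limits.

\emph{Localization.} Choose $0\le\chi\in\Lip_c(Y)$ equal to $1$ on a closed neighbourhood $N$ of $\operatorname{supp}\phi$. Let $\mathcal W_\chi$ consist of the pairs whose traces agree on $\{\chi>0\}$. The functionals $\ell_i(\zeta)=\int_{X_i}\ip f\zeta+F\zeta$ vanish on functions with zero trace. For $\zeta\in\mathcal W_\chi$ we have $\chi\zeta\in\mathcal W$, so $\sum\ell_i(\zeta)=\sum\ell_i((1-\chi)\zeta)$.

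By Hahn--Banach, $\ell_i((1-\chi)\,\cdot)$ is a norm limit of functionals $\zeta\mapsto\int_\Sigma\beta_i\zeta$ with $\beta_i\in\Lip_c(\Sigma\setminus N)$. It therefore suffices to prove \eqref{BY} for the minimizer over $\mathcal W_\chi$ of
$$\mathcal J(f)=\sum_{i=0,1}\Big(\int_{X_i}\big(|\n f_i|^2+f_i^2-2Hf_i\big)-2\int_\Sigma\beta_if_i\Big).$$

\emph{Robin coupling.} For $\ep>0$ we seek $\psi\in H^1(\Sigma)$ and a pair $f^\ep$ with
\begin{equation}\label{robin}
f^\ep_i-\Delta f^\ep_i=H,\qquad\partial_\nu f^\ep_i=\beta_i+(-1)^i\chi\psi,\qquad\ep\psi=\chi(f_1^\ep-f_0^\ep)\ \text{ on }\Sigma.
\end{equation}
Let $N_i\psi$ be the trace of the solution on $X_i$ with source $0$ and normal derivative $\psi$. By Theorem \ref{reilly}, \eqref{robin} is an equation $\mathcal T\psi=g$ with $g\in H^1(\Sigma)$, where $\mathcal T=\ep+\chi(N_0+N_1)\chi$ is bounded on $H^1(\Sigma)$.

The operators $\chi N_i\chi$ are non-negative in $L^2(\Sigma)$, and the solution defining $N_i(\chi\psi)$ has $W^{1,2}$-norm at most $C\|\psi\|_2$. So \eqref{R} with weight $1$ and the product rule give
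$$\int_\Sigma\langle D(\chi N_i(\chi\psi)),D\psi\rangle\ge-C\|\psi\|_2\|\psi\|_{H^1}.$$
Hence $\mathcal T$ is coercive for the scalar product $\Lambda\int_\Sigma\psi\tilde\psi+\int_\Sigma\langle D\psi,D\tilde\psi\rangle$, if $\Lambda=\Lambda(\ep)$ is large. The Lax--Milgram theorem solves \eqref{robin}.

The pair $f^\ep$ minimizes $\mathcal J+\ep^{-1}\int_\Sigma\chi^2(f_1-f_0)^2$ over all pairs. As $\ep\to0$, it converges strongly to the minimizer of $\mathcal J$ over $\mathcal W_\chi$, and the penalty $\ep\int_\Sigma\psi^2$ tends to zero.

On $N$ we have $\beta_i=0$ and $\chi=1$. The boundary terms in \eqref{R} are intrinsic, so we can add the two inequalities:
$$\sum_i\mathcal B_{X_i}(f^\ep,\vp)\ge\ep\int_\Sigma\big(2\vp|D\psi|^2+\psi\langle D\psi,D\vp\rangle\big)\ge-\frac\ep2\int_\Sigma\psi^2|D\phi|^2\longrightarrow0.$$
This proves \eqref{BY} for squares. Letting $\phi\to1$ gives $|\He f|\in L^2$. General $\vp$ are approximated by $(\sqrt\vp-\tau)_+^2$.

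Finally, Green's formula shows that the two normal derivatives of $f\in D(\Delta_Y)$ are opposite. By Lemmas \ref{H1} and \ref{tr}, the two traces of $|\n f|$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to verify \eqref{BE} and the volume growth. Let $F=\Delta_Yf\in\mathcal W$ and $v=|\n f|$. Then \eqref{BY} reads
\begin{equation}\label{weak}
-\int v\ip v\vp\ge\int\vp\big(|\He f|^2+\ip fF+Kv^2\big).
\end{equation}

\emph{Step 1: More weights.} We extend \eqref{weak} to bounded, compactly supported $0\le\vp\in\mathcal W$ with $v|\n\vp|\in L^2$. The Euclidean version of this approximation is in \cite{CF}. Multiplying $\vp$ by a cut-off function of $v/L$, we may assume that $\vp=0$ on $\{v>L\}$.

The discrete convolutions $\vp_r$ satisfy $|\n\vp_r|\le Cr^{-1}\fint_B|\vp-\vp_B|$ on each $r$-ball. Here $B$ is a fixed enlargement of that ball, and the subscript $B$ denotes the mean. If $v_B>2L$, then $v_B\vp\le2|v-v_B|\vp$. Write $v=(v-v_B)+v_B$, treat the cases $v_B\le2L$ and $v_B>2L$ separately, and apply the Poincar\'e inequality. This gives
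$$\int v^2|\n\vp_r|^2\le C\int\big(L^2|\n\vp|^2+\|\vp\|_\infty^2|\n v|^2\big).$$
So $v\n\vp_r\rightharpoonup v\n\vp$ in $L^2$, and \eqref{weak} passes to the limit.

\smallskip
\emph{Step 2: Bochner's inequality.} Let $f-s\Delta f=h\in\mathcal W$, with $1+Ks>0$. Insert $\vp=\zeta(v^2+\tau)^{-1/2}$, where $0\le\zeta\in\Lip_c(Y)$. Use $|\n v|\le|\He f|$ and let $\tau\to0$. We obtain, weakly,
$$(1+Ks)v-s\Delta v\le|\n h|.$$
Since $v\in\mathcal W$, the maximum principle gives $\|v\|_\infty\le(1+Ks)^{-1}\|\n h\|_\infty$. By iteration, the heat flow of $Y$ satisfies $\|\n P_th\|_\infty\le e^{-Kt}\|\n h\|_\infty$.

For $f=P_th$ with $h\in\Lip_c(Y)$, the function $v$ is therefore bounded. Then \eqref{weak} holds for all bounded $0\le\vp\in\mathcal W$, and it implies \eqref{BE} because $|\He f|^2\ge F^2/n$. Such $f$ are dense for the norm $\|f\|_{\mathcal W}+\|\Delta f\|_{\mathcal W}$. So \eqref{BE} holds in general.

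\smallskip
\emph{Step 3: Volume growth.} The usual semigroup interpolation turns \eqref{BE} into
$$|\n P_th|^2+ct(\Delta P_th)^2\le CP_t|\n h|^2\qquad(t\le1).$$
In particular $\|P_1h-h\|_\infty\le C_1\Lip(h)$ for $h\in\Lip_c(Y)$.

For $0\le k\in\Lip_c(Y)$, the Lipschitz functions $g_s=P_s\log(1+P_{1-s}k)$ satisfy $\partial_sg_s\le-c|\n g_s|^2$. Mollify in $s$ and integrate along a geodesic. This gives Wang's log-Harnack inequality \cite{Wa}:
$$P_1\log(1+k)(y)\le\log(1+P_1k(x))+C\md_Y(x,y)^2.$$
Fix a centre for the balls $B_r$. Put $L=2C_1$, $h=(1-\md_Y(\cdot,B_r)/L)_+$ and $k=e^{\Lambda h}-1$. Then $P_1h\ge\frac12$ on $B_r$. For large $\Lambda$, independent of $r$, it follows that $P_1k\ge1$ on $B_{r+L+1}$. Thus
$$\mathcal H^n(B_{r+L+1})\le\int k\le e^\Lambda\mathcal H^n(B_{r+L}).$$
The volume grows at most exponentially, and Lemma \ref{facts}(vi) applies. This proves the theorem in dimension $n$ and closes the induction.
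\end{proof}

\begin{example}\label{ideal}
An ideal hyperbolic triangle is a non-collapsed $\RCD(-1,2)$ space whose boundary consists of three lines. Glue two of them side by side, with non-zero total shear around one ideal vertex. The resulting hyperbolic surface is incomplete \cite[Section 3.4]{Th}. So the completeness hypothesis in Theorem \ref{main} cannot be omitted for non-compact boundaries.
\end{example}

\end{document}
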